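\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Existence of real birational structures\\ and of real analytic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed manifold of dimension at least three has an atlas with real birational changes of coordinates if and only if its tangent bundle satisfies a homotopy condition. The condition holds for all $3$-manifolds, all orientable $4$-manifolds and all exotic spheres. By the same strategy we prove that Thurston's existence theorem for foliations of codimension at least two holds in the real analytic category.
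\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
A birational structure is an atlas whose changes of coordinates are birational maps. Dloussky \cite{Dlo16} studied these structures on non-K\"ahler complex surfaces. They obey analytic continuation, and over $\CC$ they can be very rigid: Zhao proves in \cite{Zha19} that an Inoue surface has exactly one. Zhao also compares the existence problem with a theorem of Kwon and Sullivan \cite{KS19}, who put a geometry generated by several Lie groups on every closed prime orientable $3$-manifold. In this article we study the existence problem over $\RR$ and reduce it to homotopy theory.

Let $\Cr_n(\RR)$ be the group of real birational transformations of $\RR^n$. Let $G_n$ be the subgroup generated by the projective groups and the M\"obius groups of the coordinate subspaces of $\RR^n$ (including $\RR^n$), each acting trivially on the remaining coordinates. Thus $G_n$ is generated by finitely many Lie groups. For $G\subset\Cr_n(\RR)$, a \emph{$G$-structure} on a smooth manifold is an atlas of smooth charts whose changes of coordinates are locally restrictions of elements of $G$. If the charts are replaced by arbitrary smooth maps to $\RR^n$, one obtains Haefliger's notion of a \emph{$G$-cocycle}. A cocycle has a normal bundle and can be pulled back by any smooth map (see Section \ref{cocycles}).

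\begin{thm}\label{birthm}
Let $M$ be a closed connected manifold of dimension $n\geq 3$ and let $G$ be a group with $G_n\subset G\subset\Cr_n(\RR)$. Then $M$ has a $G$-structure if and only if $TM$ is stably isomorphic to the normal bundle of a $G$-cocycle. The structure can be chosen with the same holonomy as the cocycle.
\end{thm}

\begin{cor}\label{bircor}
The following closed smooth manifolds have a $G_n$-structure with trivial holonomy:
\begin{enumerate}
\item every manifold of dimension $3$;
\item every orientable manifold of dimension $4$;
\item every stably parallelizable manifold of dimension $n\geq3$, in particular every exotic sphere.
\end{enumerate}
Moreover every closed simply connected $5$-manifold has a real birational structure, and so does $M\times S^l$ for every closed $n$-manifold $M$ and every $l\geq 4n^2$.
\end{cor}

Analytic continuation is also the difficulty in the existence problem for real analytic foliations. Our strategy applies to that problem as well.

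\begin{thm}\label{folthm}
Let $M$ be a closed real analytic manifold and let $\tau\subset TM$ be a plane field of codimension $q\geq2$. Then $\tau$ is homotopic to the tangent field of a real analytic foliation if and only if $TM/\tau$ is the normal bundle of an analytic Haefliger cocycle. This is the case whenever $TM/\tau$ is trivial, or more generally flat.
\end{thm}

\begin{rmk}
Corollary \ref{bircor} gives one geometry, generated by finitely many Lie groups, that exists on all closed orientable smooth $4$-manifolds. In dimension three we need neither primality nor orientability, and we do not use geometrization. Our group is not the one used in \cite{KS19}.
\end{rmk}

\begin{rmk}
Trivial holonomy means that all the charts are birational images of one meromorphic map $M\dashrightarrow\RR^n$. In other words, $M$ has a field of meromorphic functions isomorphic to $\RR(x_1,\dots,x_n)$ which is generated by local coordinates at every point. This is a weak form of Nash's conjecture that every closed connected manifold is the real locus of a rational variety. That conjecture is false for smooth projective threefolds \cite{Kol98} and true for non-projective ones \cite{Kol02}. In contrast with these settings, our developing maps need not be generically injective.
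\end{rmk}

\begin{rmk}
The $C^\infty$ version of Theorem \ref{folthm} is due to Thurston \cite{Thu74}, and another proof was given by Eliashberg and Mishachev \cite{EM98}. Their constructions produce holonomy which is not analytic. As far as we know the analytic case was open, even for trivial normal bundles. The hypothesis $q\geq 2$ is necessary, since by Haefliger \cite{Hae58} a closed simply connected manifold has no analytic foliation of codimension one. For example $S^7$ has analytic foliations of every codimension $2\leq q\leq 6$ and none of codimension one.
\end{rmk}

\begin{rmk}
We do not know whether the homotopy condition of Theorem \ref{birthm} holds for every closed manifold. Both theorems concern existence only; we do not classify structures or foliations up to concordance.
\end{rmk}

\paragraph{Plan and strategy.}
In Section \ref{prelim} we use the wrinkling theorem of \cite{EM97}, as is done in \cite{EM98}, to obtain a structure which is singular only along finitely many standard wrinkles. It remains to fill a wrinkle using the allowed changes of coordinates.

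In Section \ref{birsection} we do this birationally. A wrinkle asks us to push the top of a slab through its bottom. We make room by a connected sum with a sphere whose birational structure contains a large piece of the infinite cyclic cover of $S^n\setminus S^{n-2}$.

In Section \ref{folsection} we do it for analytic foliations. We close up the wrinkle into a product with a circle factor, and replace its Morse singularities by holes along submanifolds of codimension two. These holes are filled by flows in dimension three. The flows are made transversely analytic by a version of Wilson's mirror plug \cite{Wil66}, in which an attracting orbit absorbs a change of analytic structure. The Morrey--Grauert theorem was used earlier to make plugs analytic by G. and K. Kuperberg \cite{KK96}.

\section{Preliminaries}\label{prelim}
Manifolds and maps are smooth unless otherwise stated, and analytic means real analytic. We use the Morrey--Grauert theorem \cite{Gra58} in the following form: a smooth map between analytic manifolds is a $C^\infty$ limit, on compact sets, of analytic maps.

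\subsection{Cocycles and geometric structures}\label{cocycles}
Let $\Gamma$ be a pseudogroup of analytic local diffeomorphisms of $\RR^q$. We need two examples. The first is the pseudogroup $\Gamma_q^\omega$ of all analytic local diffeomorphisms. The second, for $G\subset\Cr_q(\RR)$, consists of the analytic local diffeomorphisms which locally coincide with elements of $G$; we denote it by $G$ too.

\begin{defi}[Haefliger \cite{Hae70}]
A \emph{$\Gamma$-cocycle} on $M$ consists of an open covering $(U_i)$, maps $f_i:U_i\to\RR^q$, and for each $p\in U_i\cap U_j$ a germ $\gamma_{ij}^p$ of $\Gamma$ at $f_j(p)$, such that
\begin{itemize}
\item locally in $p$, the $\gamma_{ij}^p$ are germs of a single element of $\Gamma$;
\item $f_i=\gamma_{ij}^p\circ f_j$ near $p$, and $\gamma_{ij}^p\gamma_{jl}^p=\gamma_{il}^p$.
\end{itemize}
The derivatives of the $\gamma_{ij}^p$ define a vector bundle of rank $q$, the \emph{normal bundle}. If the $f_i$ are submersions, the cocycle is a \emph{$\Gamma$-foliation}. If moreover $\dim M=q$, it is a \emph{$\Gamma$-structure}.
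\end{defi}

A $\Cr_n(\RR)$-structure is the real analogue of a strict birational structure in the sense of \cite{Zha19}. An element of $G$ is determined by any of its germs. Hence a $G$-cocycle has a holonomy homomorphism $\pi_1(M)\to G$, defined up to conjugation.

An \emph{analytic Haefliger cocycle} is a $\Gamma^\omega_q$-cocycle, and a $\Gamma^\omega_q$-foliation is called \emph{transversely analytic}. Every flat bundle is the normal bundle of an analytic cocycle: take $f_i=0$ and linear maps $\gamma_{ij}$.

Give $M$ an analytic structure. Glue small neighbourhoods of the graphs of the $f_i$ in $U_i\times\RR^q$ by the maps $\id\times\gamma_{ij}$. We obtain an analytic manifold $E$, the \emph{graph} of the cocycle \cite{Hae70}. It carries an analytic $\Gamma$-foliation, and the cocycle is the pull-back of this foliation by the map $M\to E$ given by $p\mapsto(p,f_i(p))$.

\begin{lem}\label{smoothing}
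The tangent field of a transversely analytic foliation on a closed analytic manifold is homotopic to the tangent field of an analytic foliation.
\end{lem}
\begin{proof}
The map $M\to E$ is transverse to the foliation of $E$. Approximate it by an analytic map and pull back the foliation.
\end{proof}

\subsection{Wrinkles}
Let $m=q+k$ with $q\geq2$ and $k\geq 0$. We use coordinates $(y,z,x)\in\RR^{q-1}\times\RR\times\RR^k$. For $Q(x)=\pm x_1^2\pm\dots\pm x_k^2$ put
\[
w(y,z,x)=\bigl(y,\ z^3+3(|y|^2-1)z+Q(x)\bigr),\qquad \Delta=\{x=0,\ |y|^2+z^2\leq1\}.
\]
A \emph{wrinkle} of a map to $\RR^q$ is an open set, identified with a neighbourhood $N$ of $\Delta$, on which the map is $e\circ w$ for some embedding $e$ of a neighbourhood of $w(\Delta)$ into $\RR^q$. The neighbourhood $N$ may be very thin, and $e$ is only smooth.

The \emph{regularized differential} is obtained from the differential by increasing the $z$-derivative of the last component of $w$ near $\Delta$, so that it becomes positive on $\Delta$. It is surjective everywhere.

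\begin{thm}[Eliashberg--Mishachev \cite{EM97}]\label{wrinkling}
Let $B$ be a closed $m$-ball and let $f:B\to\RR^q$ be a map. Let $\Phi:TB\to\RR^q$ be fiberwise linear and surjective, with $\Phi=df$ near $\partial B$. There is a map, arbitrarily $C^0$-close to $f$ and equal to $f$ near $\partial B$, which is a submersion outside finitely many disjoint wrinkles, and whose regularized differential is homotopic to $\Phi$ through fiberwise surjections relative to $\partial B$.
\end{thm}

\begin{prop}\label{global}
Let $M$ be a closed $m$-manifold, let $\nu$ be the normal bundle of a $\Gamma$-cocycle on $M$, and let $\Phi:TM\to\nu$ be a fiberwise surjection. There is a $\Gamma$-cocycle on $M$ which is a foliation outside finitely many disjoint wrinkles of its local maps, and such that the kernel of the regularized differential is homotopic to $\ker\Phi$. If $\Gamma=G$, the two cocycles have the same holonomy.
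\end{prop}
\begin{proof}
Let $f:M\to E$ be the map to the graph. Triangulate $M$ so that each simplex is mapped into a foliated chart. Transversality to the foliation is an open condition on $1$-jets, and $(f,\Phi)$ gives a formal solution. By holonomic approximation \cite[Chapter 3]{EM02}, after $C^0$-small perturbations of the triangulation and of $f$, and a homotopy of $\Phi$, we can assume that near the $(m-1)$-skeleton $\Phi$ is the normal component of $df$. In each top-dimensional simplex apply Theorem \ref{wrinkling} to the transverse coordinates of $f$, keeping its other coordinates. The new map $M\to E$ is homotopic to the original one. Pull back the foliation by it.
\end{proof}

\begin{defi}
A \emph{$\Gamma$-filling} of a wrinkle $(N,e)$ is a $\Gamma$-foliation of $N$ which, outside a compact subset, is the $\Gamma$-foliation defined by $e\circ w$.
\end{defi}

\section{Birational structures}\label{birsection}
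In this section $q=n\geq3$ and $k=0$.

\subsection{Description of the local model}
In the following formulas the coordinates which are not mentioned are fixed.

\begin{lem}\label{group}
The group $G_n$ contains:
\begin{enumerate}
\item the maps $x_2\mapsto a(x_1)x_2+b(x_1)$ with $a,b\in\RR(x_1)$ and $a\neq0$;
\item the map $u\mapsto(1+ix_1)u$, where $u=x_2+ix_3$;
\item for $n=4$, the changes of coordinates between the three affine charts of $\PP^2(\CC)$.
\end{enumerate}
\end{lem}
\begin{proof}
The group contains all affine maps. Composing $(x_1,x_2)\mapsto(1/x_1,x_2/x_1)$ with $x_1\mapsto1/x_1$, we see that we can multiply any coordinate by any other. In the coordinates $(s,x_2)$ with $s=x_1/x_2$, the inversion of the $(x_1,x_2)$-plane reads $x_2\mapsto 1/((1+s^2)x_2)$. So $G_n$ contains $x_2\mapsto(1+x_1^2)x_2$. Factoring $a$ over $\RR$ gives all the maps $x_2\mapsto a(x_1)x_2$. Conjugating a translation by them gives 1).

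The map in 2) is $x_3\mapsto x_3+x_1x_2$ followed by $x_2\mapsto(1+x_1^2)x_2-x_1x_3$. Both are products of linear maps and maps of type 1). Finally, put $\zeta=x_1+ix_2$. The map $\zeta\mapsto1/\zeta$ is a M\"obius transformation, and $(\zeta,u)\mapsto(\zeta,\zeta u)$ is in $G_4$ because $\zeta=x_1(1+ix_2/x_1)$. This gives 3).
\end{proof}

\begin{lem}\label{density}
Let $e,h$ be embeddings of a closed $n$-ball $K$ into $\RR^n$. There exists $\sigma\in G_n$, which is an analytic diffeomorphism near $e(K)$, such that $\sigma\circ e$ is arbitrarily $C^1$-close to $h$.
\end{lem}
\begin{proof}
We follow Anders\'en and Lempert \cite{AL92}. After a reflection, $h\circ e^{-1}$ is the time-one map of a time-dependent vector field. We approximate this field by one which is polynomial in space and piecewise constant in time.

By \cite{AL92}, the polynomial vector fields on $\CC^n$ are spanned by the fields $\lambda(x)^jv$ and $\lambda(x)^j\mu(x)v$, where $\lambda,\mu$ are linear forms with $\lambda(v)=0$ and $\mu(v)=1$. The same holds over $\RR$, because the real triples $(\lambda,\mu,v)$ are Zariski dense among the complex ones. For such a field $X$, the map $x\mapsto x+\epsilon X(x)$ is linearly conjugate to a map of Lemma \ref{group}.1. Euler's method approximates the flow by compositions of these maps, in the $C^1$ topology on compact sets.
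\end{proof}

Give $S^n$ its M\"obius structure. Let $C\subset S^n$ be a round sphere of codimension two, and let $\Omega$ be the infinite cyclic cover of $S^n\setminus C$ with the induced $G_n$-structure.

\begin{lem}\label{cover}
Every compact subset of $\Omega$ has a neighbourhood which embeds, preserving the $G_n$-structure, into a $G_n$-manifold $\Sigma$ diffeomorphic to $S^n$.
\end{lem}
\begin{proof}
Let $\Omega'=\RR\times\RR^{n-1}$, with coordinates $(\theta,u)$ and with the $G_n$-structure given by the local charts $(\tan\theta,u)$ and $(\cot\theta,u)$. We first embed $\Omega$ into $\Omega'$. By a M\"obius transformation, $S^n\setminus C$ becomes $\{\zeta\neq0\}\subset\RR^n$, where $\zeta=x_1+ix_2$. On $\Omega$ the argument $\theta$ of $\zeta$ is a real valued function. Consider the map
\[
\Omega\to\RR\times\CC\times\RR^{n-3}=\Omega',\qquad \Bigl(\theta,\ \frac{x_3+i}{\zeta},\ x_4,\dots,x_n\Bigr).
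\]
It is an open embedding, since $e^{i\theta}(x_3+i)/\zeta=(x_3+i)/|\zeta|$ determines $x_3$ and $|\zeta|$ smoothly. In the chart $s=\tan\theta$, it is the projective map
\[
(x_1,x_2,x_3)\mapsto(x_2/x_1,\ x_3/x_1,\ 1/x_1)
\]
followed by division of the last two coordinates, seen as a complex number, by $1+is$. So it preserves the structures by Lemma \ref{group}.

Now consider the meromorphic map
\[
F(x)=\frac{\tan|x|}{|x|}\,x,\qquad x\in\RR^n.
\]
On the half-space $x_1>0$ put $u=(x_2,\dots,x_n)/x_1$. Let $\theta$ be the continuous solution of $\tan\theta=\tan|x|/\sqrt{1+|u|^2}$ which tends to $0$ with $|x|$. Then $(\theta,u)$ is an analytic diffeomorphism from the half-space onto $\{\theta>0\}\subset\Omega'$, and $F=\tan\theta\cdot(1,u)$. Hence the half-space is covered by charts of the form $g\circ F$ with $g\in G_n$. The same holds for all the half-spaces $\pm x_i>0$, and $F$ itself is a chart near $0$. This defines a $G_n$-structure on $\RR^n$. Since $\theta\mapsto\theta+\pi$ is an automorphism of $\Omega'$, every relatively compact open subset of $\Omega'$ embeds into one of the balls $\{|x|\leq j\pi+\pi/4\}$, $j\in\ZZ_{\geq 0}$.

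Near the boundary of such a ball, $F$ is a radially increasing diffeomorphism onto a neighbourhood of the unit sphere. Use it to glue the exterior of the unit ball in $S^n=\RR^n\cup\{\infty\}$. The result is $\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{birthm}}

\begin{prop}\label{birfilling}
Every wrinkle $(N,e)$ with $k=0$ has a $G_n$-filling.
\end{prop}
\begin{proof}
\emph{The slab and the finger.} Write $w=(y,t)$. For small $\epsilon$ the set
\[
W=\{|y|\leq1+\epsilon,\ |y|^2+z^2\leq(1+2\epsilon)^2\}
\]
is contained in $N$. Rescaling $z$, we identify it with $D\times[0,1]$, with coordinates $(y,s)$, where $D=\{|y|\leq1+\epsilon\}$. We have $\partial_st>0$ near $\partial W$. Put $g_0=t(\cdot,0)$ and $g_1=t(\cdot,1)$. The difference $g_1-g_0$ is the product of a positive function and $2|y|^2+(1+2\epsilon)^2-3$. So it is negative on a disc of radius less than $1$, has a simple zero along its boundary, and is positive outside.

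Extend $t$ to $W^+=D\times[0,2]$, so that $\partial_st>0$ for $s\geq1$ and $g_2=t(\cdot,2)$ is slightly larger than $\max(g_0,g_1)$. Define the slab and the finger, two subsets of $D\times\RR$, by
\[
S=\{g_0\leq t\leq g_2\},\qquad \Lambda=\{g_1\leq t\leq g_2\}.
\]
For small $\epsilon$ both lie in the interior of a closed ball $K$ on which $e$ is defined. We give $K$ the structure defined by the chart $e$. The map $(y,t)$ identifies $D\times[1,2]$ with $\Lambda$. Choose also a function $t^+$ on $W^+$ with $\partial_st^+>0$ and with $t^+=t$ near $\partial W^+$. Then $(y,t^+)$ identifies $W^+$ with $S$.

\emph{A round ball in the slab.} For small $\delta>0$, let $B\subset S$ be obtained by rounding the edges of $\{|y|\leq1+\epsilon/2,\ \delta\leq t-g_0\leq3\delta\}$, and let $C=\{|y|=1,\ t-g_0=2\delta\}$. The finger crosses $\partial B$ transversally in two discs. Its intersection with $B$ is a solid cylinder, disjoint from $C$ and encircled once by $C$. The closure of $\Lambda\setminus B$ has two components. The upper one, $\Lambda_+$, is contained in $S$ and contains a neighbourhood in $\Lambda$ of the top and of the lateral side of $\Lambda$. We call the lower one $\Lambda_-$.

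There is an embedding $h:K\to\RR^n$ which maps $(B,C)$ to a round ball and a round sphere of codimension two. By Lemma \ref{density} we can replace the chart $e$ by a compatible chart which is $C^1$-close to $h$. Perturbing $(B,C)$ slightly, which preserves the properties above, we can assume that $B$ and $C$ are round in this chart. From now on we view $K$ as a subset of $S^n$.

\emph{Embedding the finger.} Let $O$ be the closure of $S^n\setminus B$. Both $O$ and $\Lambda$ are simply connected and disjoint from $C$. Lift them to subsets $\tilde O,\tilde\Lambda$ of $\Omega$ so that the lifts agree on $\Lambda_+$. A loop which goes down through $\Lambda\cap B$ and returns through $O$ links $C$ once. Therefore the lift of $\Lambda_-$ is disjoint from $\tilde O$, and $\tilde\Lambda\cap\tilde O$ is exactly the lift of $\Lambda_+$.

By Lemma \ref{cover}, embed a neighbourhood of $\tilde O\cup\tilde\Lambda$ into $\Sigma$. By the disc theorem, the resulting embedding $O\to\Sigma$, with its germ along $\partial O$, extends to a diffeomorphism $S^n\to\Sigma$. Pull back the structure of $\Sigma$ and restrict it to $S$. We obtain a new $G_n$-structure on $S$, unchanged outside $B$. We also obtain an embedding $\iota$ of $\Lambda$, with its old structure, into $S$, with its new structure. It is the inclusion on $\Lambda_+$ and maps the rest of $\Lambda$ into $B$. It extends slightly beyond the bottom of $\Lambda$.

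\emph{Conclusion.} Through our two identifications, $\iota$ is an embedding of $D\times[1,2]$ into $W^+$ which is the identity near $(D\times\{2\})\cup(\partial D\times[1,2])$. An isotopy fixed near this set shrinks $D\times[1,2]$ into any neighbourhood of it. Hence $\iota$ is isotopic to the inclusion, and there is a diffeomorphism of $W^+$, equal to the identity near $\partial W^+$, which coincides with $\iota$ near $D\times[1,2]$. Pull back the new structure by this diffeomorphism. Near $\partial W^+\cup(D\times[1,2])$, and in particular near $\partial W$, it is the structure defined by $e\circ(y,t)$. Its restriction to $W$ gives the filling.
\end{proof}

We now prove Theorem \ref{birthm}. The condition is necessary, because a $G$-structure is a cocycle with normal bundle $TM$.

Conversely, consider a cocycle whose normal bundle $\nu$ is stably isomorphic to $TM$. Since $n+1>\dim M$, we have $\nu\oplus\RR\cong TM\oplus\RR$. Thus $TM$ is the orthogonal complement of a unit section $\xi$ of $\nu\oplus\RR$. Pulling back by a map homotopic to the identity, we can assume that on a ball $B$ the cocycle is the constant map to $0\in\RR^n$. As $S^n$ is $(n-1)$-connected, we can also assume that $\xi=(0,1)$ outside a smaller ball. Then $\xi|_B$ is a map to $S^n\subset\RR^n\oplus\RR$. Identify $(0,1)\in S^n$ with $0\in\RR^n$ by stereographic projection, and replace the cocycle on $B$ by the pull-back of the M\"obius structure by $\xi|_B$. The normal bundle of the new cocycle is $\xi^\perp\cong TM$.

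Apply Proposition \ref{global} to this isomorphism and fill the wrinkles by Proposition \ref{birfilling}. We obtain a $G$-structure. Since $n\geq3$, modifications inside disjoint balls do not change the holonomy. \qed

\subsection{Proof of Corollary \ref{bircor}}
We can assume that $M$ is connected. By Theorem \ref{birthm} it suffices to find a manifold $X$ of the same dimension, with a structure of the required kind, and a map $\varphi:M\to X$ such that $\varphi^*TX$ is stably isomorphic to $TM$.

\paragraph{Stably parallelizable manifolds.} Take a constant map to $\RR^n$. Homotopy spheres are stably parallelizable by \cite{KM63}.

\paragraph{Dimension three.} Let $L=\det TM$. Wu's relation $w_2=w_1^2$ shows that $TM\otimes L$ has $w_1=w_2=0$, so it is trivial. Thus $TM\cong L^{\oplus3}$. A nowhere vanishing vector field gives three sections of $L$ without common zero, hence a map to $\PP^2(\RR)$ which pulls back $\mathcal O(1)$ to $L$. Take $X=\PP^2(\RR)\times\RR$, whose tangent bundle is $\mathcal O(1)^{\oplus3}$.

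\paragraph{Dimension four.} Orient $M$ and let $\sigma$ be its signature. We claim that the intersection form has a characteristic vector of square $\sigma$. If the form is definite, it is diagonalizable by Donaldson's theorem \cite{Don87}. If it is odd and indefinite, it is diagonalizable by the classification of indefinite forms. In both cases take the sum of the basis vectors. If it is even and indefinite, it has a hyperbolic summand and $8$ divides $\sigma$; take $2v$ with $v^2=\sigma/4$.

The class $w_2(M)$ has an integral lift, and modulo torsion any two characteristic vectors differ by twice a vector. So $w_2(M)$ has an integral lift $c$ with $c^2=\sigma$. Let $\varphi:M\to X=\PP^2(\CC)$ pull back the hyperplane class to $c$. Then
\[
w_2(\varphi^*TX)=w_2(M),\qquad p_1(\varphi^*TX)=3c^2=3\sigma=p_1(M).
\]
These two classes determine a stable oriented bundle on a closed oriented $4$-manifold \cite{DW59}. By Lemma \ref{group}, $X$ has a $G_4$-structure with trivial holonomy.

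\paragraph{Dimension five.} Let $X=\SU(3)/\SO(3)$, seen as the variety of symmetric unitary matrices of determinant one. The Cayley transform identifies it birationally with the hypersurface $\operatorname{tr}A=\det A$ in the space of real symmetric matrices. This equation is linear in $a_{11}$, and the five other entries form a birational chart at $A=0$. The translates of this chart by $\SU(3)$ give a birational structure.

We have $\pi_2(X)=\ZZ/2$, $w_2(X)\neq0$ and $\pi_4(X)=0$. A closed simply connected $5$-manifold $M$ is homotopy equivalent to a complex with cells of dimensions $0,2,3,5$. Hence there is a map $\varphi:M\to X$ with $\varphi^*w_2(X)=w_2(M)$. Since $H^4(M,\ZZ)=0$ and $\pi_3(BO)=\pi_5(BO)=0$, a stable bundle on $M$ is determined by $w_2$.

\paragraph{Products with spheres.} Let $\gamma$ be the tautological bundle on the Grassmannian of $n$-planes in $\RR^{2n}$, and let $Y$ be the total space of $(\gamma\otimes\gamma)\oplus(\gamma^\perp)^{\oplus(2n-1)}$. It has dimension $4n^2-n$ and is covered by affine spaces with birational changes of coordinates. The tangent bundle of the Grassmannian is $\gamma\otimes\gamma^\perp$, so $TY$ is stably isomorphic to $\gamma$. Take $X=Y\times\RR^{n+l-\dim Y}$, and let $\varphi$ be given by the Gauss map of an immersion of $M$ into $\RR^{2n}$. \qed

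\section{Analytic foliations}\label{folsection}
A line field can be approximated by an analytic line field, so Theorem \ref{folthm} is clear for leaves of dimension at most one. In this section $q\geq2$ and $k\geq2$.

\subsection{Description of the local models}
\subsubsection{Flows in dimension three}
Let $A=S^1\times[-1,1]$, and let $\mathcal A_0$ be its usual analytic structure. We denote by $\theta$ the coordinate on $S^1$.

\begin{lem}\label{plug}
Let $\mathcal A$ be an analytic structure on the smooth manifold $A$ which coincides with $\mathcal A_0$ near $\partial A$. There is a transversely analytic foliation by curves of $A\times[0,1]$, vertical near the boundary, which induces $\mathcal A$ on $A\times\{0\}$ and $\mathcal A_0$ on $A\times\{1\}$.
\end{lem}
\begin{proof}
Consider the vector field $V=(\xi^2+\eta^2-1)\partial_\xi-\eta\partial_\eta$ on the strip $|\xi|\leq2$. It has a sink at $(-1,0)$ and a saddle at $(1,0)$. Since $\eta$ decays along orbits, an orbit which enters at $(-2,\eta)$ either leaves through $\xi=2$ or converges to one of the two zeros. It leaves if $|\eta|$ is large, and it converges to the sink if $\eta=0$. Both conditions are open, and only two orbits, exchanged by $\eta\mapsto-\eta$, converge to the saddle. So for some $b>0$ the orbit converges to the sink when $|\eta|<b$ and leaves when $|\eta|>b$.

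Let $R$ be the part of the strip between the orbits through $(-2,\pm b')$, where $b'>b$. The analytic field $V+\partial_\theta$ has no zero on $S^1\times R$. Identify the entrance with $A$ by rescaling $\eta$. If $b'$ is close to $b$, then $\mathcal A$ and $\mathcal A_0$ coincide outside a compact subset of the open annulus $A'=\{|\eta|<b\}$.

Extend this identification to a diffeomorphism $S^1\times R\to A\times[0,\frac12]$ which makes the orbits vertical near the boundary. Put the mirror image of the foliation on $A\times[\frac12,1]$. We obtain a transversely analytic foliation, vertical near the boundary, which induces $\mathcal A_0$ on both ends.

Let $T$ be a small transverse torus around the attracting closed orbit in the first half. The flow maps $A'$ diffeomorphically onto an open subset of $T$. On the orbit segments from $A'$ to $T$, replace the transverse structure by the one transported from $\mathcal A$. This gives a transverse analytic structure outside the solid torus bounded by $T$, and it induces $\mathcal A$ on the entrance.

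Now $T$ has two analytic structures, one from each side. By the Morrey--Grauert theorem there is an analytic diffeomorphism between them which is close to the identity, hence isotopic to it. Use the isotopy to modify the foliation in a collar of $T$, so that the transit map through the collar is this diffeomorphism. The two transverse structures then match.
\end{proof}

A nowhere vanishing closed $1$-form $\alpha$ on a manifold $U$ defines a transversely analytic foliation of codimension two on $S^1\times U$. Its transverse coordinates are $(\theta,t)$, where $t$ is a local primitive of $\alpha$. We denote it by $\mathcal F_\alpha$.

\begin{lem}\label{flow}
Let $\alpha$ be a nowhere vanishing closed $1$-form defined near the boundary of the disc $D^2$. Then $\mathcal F_\alpha$ extends to a transversely analytic foliation by curves of $S^1\times D^2$.
\end{lem}
\begin{proof}
Extend $\alpha$ to a closed form with Morse zeros on $D^2$. If the period along $\partial D^2$ is not zero, we allow one pole, near which the form is a constant multiple of the angular form. Choose a vector field $V$ which spans $\ker\alpha$ outside these singular points. We can assume that in local coordinates $(u,v)$ it is radial near the pole, is a rotation field near a center $t=\pm(u^2+v^2)$, and equals $u\partial_u-v\partial_v$ near a saddle $t=uv$.

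Let $a$ be a function supported in these charts and equal to $1$ near the singular points. The field $V+a\partial_\theta$ has no zero. Where $a=0$ it defines $\mathcal F_\alpha$; we call this transverse structure the outer one. Near the singular points the field is analytic in $(\theta,u,v)$, which gives an inner transverse structure. We have to connect the two.

At the pole take $a$ radial. The transit from an outer circle to an inner circle changes $\theta$ by a constant, so the structures match.

At a center take $a$ radial too. The return map to the annulus lying over a radius is $(\theta,t)\mapsto(\theta+\phi(t),t)$, where $\phi$ is constant near both ends of the radius. Transport the coordinates $(\theta,t)$ once around. This structure matches the inner and the outer ones. On the annulus it returns to a structure which differs from the initial one only on a compact subset.

At a saddle, rescale the coordinates so that the chart contains the square $|u|,|v|\leq2$. Take $a=\beta(u)\beta(v)$, where $\beta=1$ on $[-1,1]$ and $\beta$ has compact support in $(-2,2)$. Near a separatrix, $a$ depends on only one of the two variables. So the transit from a side of the square to the inner region changes $\theta$ by a constant, and the two structures match along the four separatrices. In each open quadrant, transport the outer structure from the two sides of the square to the annulus lying over the diagonal $|u|=|v|$. The two resulting structures agree for small $|t|$, where both are the inner one. They agree near the corner, where the orbits miss the support of $a$.

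We are left with finitely many disjoint transverse annuli. On each of them two analytic structures meet; one is given by product coordinates $(\theta,t)$, and the other agrees with it outside a compact subset. Insert the plug of Lemma \ref{plug} along each annulus.
\end{proof}

\subsubsection{Closed forms with holes}
Put $d=k+1\geq3$ and let $U$ be a connected open subset of $\RR^d$.

\begin{defi}
A \emph{hole} is a compact subset of $U$ identified with $Y\times D^2$, where $Y$ is a closed manifold of dimension $d-2$, possibly disconnected. A \emph{form with holes} consists of finitely many disjoint holes and of a closed $1$-form with Morse zeros, defined near the complement of their interiors. Near the boundary of each hole, the form must be the pull-back of a nowhere vanishing closed form defined near $\partial D^2$.
\end{defi}

The complement of the holes is connected, because they are tubular neighbourhoods of submanifolds of codimension two.

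\begin{lem}\label{holes}
Let $f(z,x)=z^3-3z+Q(x)$, and let $U$ be a connected open neighbourhood of $[-1,1]\times\{0\}$ in $\RR\times\RR^k$. There is a form with holes on $U$ which has no zeros and coincides with $df$ outside a compact subset.
\end{lem}
\begin{proof}
We use two moves. The coindex of a zero is $d$ minus its index.

\emph{First move: a zero of index $i$, with $0<i<d$, can be replaced by a minimum, a maximum and a zero of coindex $i-1$.} In a small ball write a primitive as $-|u|^2+|v|^2$, with $u\in\RR^i$ and $v\in\RR^{d-i}$. For small $\rho$, let $g(r)$ be equal to $r^2$ near $0$ and to $-r^2$ for $r\geq2\rho$, with a nondegenerate maximum at $\rho$ and no other positive critical point. Replace the primitive, inside the ball, by a function $F$ of $|u|$ and $|v|$ such that
\begin{itemize}
\item $F(u,0)=g(|u|)$ and $F(0,v)=|v|^2$;
\item $F=|u|^2+|v|^2$ near the origin;
\item $F=g(|u|)-|v|^2$ near the sphere $\{|u|=\rho,\ v=0\}$.
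\end{itemize}
The only critical points with $u=0$ or $v=0$ are the origin and this sphere of maxima, and no other critical points accumulate on them. So the other critical points form a compact subset of $\{u\neq0,\ v\neq0\}$. The part of the ball in this set is the product of $S^{i-1}\times S^{d-i-1}$ and an open quarter disc. We enclose the other critical points in one hole with $Y=S^{i-1}\times S^{d-i-1}$. Finally we perturb $F$ near the sphere by a height function. The sphere is replaced by a maximum and a point of coindex $i-1$.

The same move holds with index and coindex exchanged. By iteration, a zero of index $i<d$ is replaced by minima and maxima only, and the number of minima exceeds the number of maxima by $(-1)^i$. The two critical points of $f$ have consecutive indices. If one of these is $d$, we argue with $-f$. In all cases we obtain a form with holes whose zeros are minima and maxima, in equal numbers.

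\emph{Second move: a minimum and a maximum can be cancelled.} Let $\alpha$ be the form. We first arrange that the two zeros are joined by an arc on which $\alpha$ is positive.

Join them by an embedded arc which avoids the holes and the other zeros and is radial in Morse coordinates near its ends. We can take it made of finitely many segments, each tangent or transverse to the leaves of $\alpha$. Surround each descending segment by a thin flow box $D^k\times I$ in which $\alpha=dt$. Tilt the tangent segments and push the descending ones off the axes of the boxes. We get a smooth arc on which $\alpha$ is positive outside the boxes and near their boundaries. It crosses each box once, from the lateral side to the lateral side. After a $t$-dependent rotation of $D^k$, we can take this crossing inside a half-plane $\{ru_0:0<r\leq1\}\times I$.

In the orbit space $[0,1]\times I$ of the action of $O(k)$ on the box, the crossing cuts the rectangle into two discs. Keep $dt$ near the boundary of the rectangle. Near the crossing use instead the differential of a function which has positive derivative along it and equals $t$ plus a constant near each of its ends. The two discs, slightly shrunk, give two new holes with $Y=S^{k-1}$. After doing this in all boxes, $\alpha$ is positive on the interior of the arc.

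Prolong the arc slightly beyond both zeros. It has a tubular neighbourhood with an action of $O(k)$ which fixes the arc and preserves $\alpha$. Indeed, near the zeros we use the rotations of the Morse coordinates around the arc. These give flow box coordinates near both ends of the middle part of the arc, and we extend them along that part.

The orbit space of this neighbourhood is a half-disc whose diameter is the arc. The form $\alpha$ is negative on the two prolongations. Near the diameter, replace $\alpha$ by an invariant closed form which is negative on the whole diameter and equals $\alpha$ near its ends. Keep $\alpha$ near the rest of the boundary. The remaining part of the half-disc gives one more hole with $Y=S^{k-1}$, and the two zeros have disappeared.
\end{proof}

\subsection{Proof of Theorem \ref{folthm}}
\subsubsection{Filling a wrinkle}

\begin{prop}\label{folfilling}
Every wrinkle $(N,e)$ with $q\geq2$ and $k\geq2$ has a $\Gamma_q^\omega$-filling.
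\end{prop}
\begin{proof}
Write $w=(y,t)$. Changing the signs of $z$ and $t$ if necessary, we assume that the coefficient of $x_1^2$ in $Q$ is $+1$.

\emph{Closing up the parameter space.} On the plane $P=\{z=x_2=\dots=x_k=0\}$ we have $w=(y,x_1^2)$. Let $Z\subset P\cap N$ be the boundary of the thin cylinder $\{|y|\leq1+2\epsilon,\ 0\leq x_1\leq\epsilon\}$, rounded so that it still contains $Z_0=\{|y|\leq1+\epsilon,\ x_1=0\}$. If $q\geq3$, attach a small $1$-handle to its upper face. Then $Z\cong S^1\times Z'$, where $Z'$ is a point if $q=2$ and $Z'=S^{q-2}$ otherwise. The map $w$ embeds $Z$ as a hypersurface of $\RR^q$. We call the closure of $Z\setminus Z_0$ the cap.

Extend $w|_Z$ to an immersion $j$, from a neighbourhood of $(Z\times\{0\})\cup w(\Delta)$ in $Z\times\RR$ to $\RR^q$, such that $j(y,t)=(y,t)$ over $Z_0$. Near $\Delta\cup Z$ we can write $w=j\circ(\pi,t)$, where $\pi$ has values in $Z$, and where $(\pi,t)$ is the old $(y,t)$ near $\Delta$.

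Along the cap $w$ is a submersion, and $\ker dw$ has the basis
\[
3(|y|^2-1)\partial_{x_1}-2x_1\partial_z,\quad \partial_{x_2},\ \dots,\ \partial_{x_k}.
\]
On $\partial Z_0$ the first vector is a positive multiple of $\partial_{x_1}$. Hence the functions $x_i$ extend, from a neighbourhood of $\Delta\cup Z_0$, to new functions vanishing on $Z$ such that $(\pi,t,x)$ are coordinates near the cap. Extend $\lambda=|y|^2-1$ from $Z_0$ to a function on $Z$ which is positive on the cap. Near the cap, define a new function $z$ by $t=z^3+3\lambda z+Q(x)$. From now on we write $y$ for $\pi$. We have identified a neighbourhood of $\Delta\cup Z$ with an open subset of $Z\times\RR\times\RR^k$, on which
\[
w=j\bigl(y,\ z^3+3\lambda(y)z+Q(x)\bigr).
\]

\emph{Removing the cusps.} Let $\kappa$ be an odd function with compact support such that $\kappa'(0)=1$, $\kappa'$ is non-increasing on $[0,1]$, and $\kappa'\leq0$ on $[1,\infty)$. Let $\beta(x)$ have small support and be equal to $1$ near $0$. For $\eta>0$, choose a function $\mu\geq0$ on $Z$, bounded independently of $\eta$, which is supported in $\{\lambda>-\eta^2\}$ and satisfies $\mu>\lambda$. Replace $t$ by
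\[
z^3+3\lambda(y)z-3\eta\,\beta(x)\mu(y)\kappa(z/\eta)+Q(x).
\]
For small $\eta$ this modification is supported in our neighbourhood, and the $x$-derivative vanishes only at $x=0$. There the $z$-derivative is $3(z^2+\lambda-\mu\kappa'(z/\eta))$. It is even in $z$ and negative at $0$. If $\mu(y)>0$, it has positive derivative on $(0,\eta]$ and is positive on $[\eta,\infty)$. So for every $y\in Z$ it has exactly two zeros, both simple.

Make the two critical values equal to $\pm2$ by an increasing affine change of $t$ depending on $y$. Then rescale $x$ and reparametrize $z$. Near the union of the segments joining the two critical points, our map to $\RR^q$ takes the form
\[
h\circ(\id\times f):Z\times U\to\RR^q.
\]
Here $f$ and $U$ are as in Lemma \ref{holes}, and $h$ is an immersion of a neighbourhood of $Z\times[-2,2]$ into $\RR^q$. Everywhere else the map is a submersion.

\emph{Making $h$ analytic.} Give $Z=S^1\times Z'$ its product analytic structure, and approximate $h$ by an analytic immersion $h'$. Let $U'\Subset U$ be a smaller connected neighbourhood of the segment. With a cutoff function on $U$, interpolate linearly between $h'\circ(\id\times f)$ on $Z\times U'$ and $h\circ(\id\times f)$ outside a compact subset of $Z\times U$. The interpolation takes place in a compact set on which the latter map is a submersion. So it creates no critical points if $h'$ is close to $h$.

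\emph{Filling.} On the regular part of $Z\times U'$, the transverse analytic structure is now given by $(y,f)$. Let $\alpha$ be the form with holes provided by Lemma \ref{holes} on $U'$. Outside the holes, use the foliation whose transverse coordinates are $y\in Z$ and the local primitives of $\alpha$. Over a hole we have
\[
Z\times Y\times D^2=Z'\times Y\times(S^1\times D^2).
\]
Foliate it by the sets $\{p\}\times Y\times\ell$, where $\ell$ is a leaf of the foliation given by Lemma \ref{flow}. These leaves have dimension $(d-2)+1=k$. The foliations and their transverse structures agree near the boundary of the hole.
\end{proof}

\subsubsection{The homotopy class of the plane field}
Propositions \ref{global} and \ref{folfilling} already produce a foliation. It remains to control its tangent field.

Let $\Gr=\SO(m)/(\SO(k)\times\SO(q))$ be the Grassmannian of oriented $k$-planes in $\RR^m$. It is simply connected. Two oriented plane fields on a ball of $\RR^m$ which agree near the boundary therefore have a difference class in $\pi_m(\Gr)$. It vanishes if and only if they are homotopic relative to the boundary.

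Consider the transversely analytic foliations of $\RR^q\times\RR^k$ which, outside a compact set, are defined by the projection to $\RR^q$. Let $\mathcal R\subset\pi_m(\Gr)$ be the set of difference classes between their tangent fields and the constant field.

\begin{lem}\label{subgroup}
The set $\mathcal R$ is a subgroup.
\end{lem}
\begin{proof}
It contains $0$, and it is closed under addition because supports can be translated apart. Let $r$ be the reflection $x_1\mapsto-x_1$. If a foliation has class $\delta$, its image by $r$ has class $\bar\delta=-r_*\delta$, where $r$ acts on $\Gr$ by conjugation.

Conjugation by a reflection acts trivially on $\pi_i(\SO(l))\otimes\QQ$ for $i\neq l-1$, because it fixes the Pontryagin classes and changes only the Euler class. Thus $r_*$ acts rationally trivially on both ends of the exact sequence
\[
\pi_m(\SO(m))\to\pi_m(\Gr)\to\pi_{m-1}(\SO(k)\times\SO(q)).
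\]
Being an involution, it acts trivially on $\pi_m(\Gr)\otimes\QQ$. So $\delta+\bar\delta$ has finite order $a$, and $-\delta=(a-1)\delta+a\bar\delta$ belongs to $\mathcal R$.
\end{proof}

\begin{lem}\label{defect}
The filling in Proposition \ref{folfilling} can be chosen so that its tangent field is homotopic, with compact support, to the kernel of the regularized differential.
\end{lem}
\begin{proof}
We first create a wrinkle with the same $Q$ in a trivial foliation. Choose a function $H(y,z)$ which equals $z^3+3(|y|^2-1)z$ near the closed unit ball, has $\partial_zH>0$ outside this ball, and equals $z$ outside a compact set. Let $\beta(x)$ be a cutoff function equal to $1$ near $0$. For small $\eta$ the map
\[
\bigl(y,\ z+\beta(x)(\eta H(y,z/\eta)-z)+Q(x)\bigr)
\]
has exactly one wrinkle, and the $x$-derivative of its last component vanishes only at $x=0$. In its regularized differential we can therefore increase the $z$-coefficient until it is positive everywhere, and then interpolate linearly with the differential of $(y,z+Q(x))$. This is a compactly supported homotopy of surjections. Note that $(y,z+Q(x))$ becomes the projection to $\RR^q$ after a change of coordinates.

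Shrink $N$ to a ball on which both this wrinkle and the given one are defined. Fill both with the same choices in the proof of Proposition \ref{folfilling}. The embedding $e$ affects the tangent field only through the small perturbation from $h$ to $h'$. So the two fillings differ from the regularized plane field by the same class $\delta$. The auxiliary wrinkle shows that $\delta\in\mathcal R$, and Lemma \ref{subgroup} gives $-\delta\in\mathcal R$. Rescale a foliation of class $-\delta$ and insert it into a compatibly oriented flow box of the filling, using analytic transverse coordinates. The difference class becomes zero.
\end{proof}

We can now prove Theorem \ref{folthm}. The condition is necessary, since an analytic foliation is an analytic cocycle and homotopic plane fields have isomorphic normal bundles. Conversely, apply Proposition \ref{global} to the projection $TM\to TM/\tau$, and fill the wrinkles as in Lemma \ref{defect}. We obtain a transversely analytic foliation whose tangent field is homotopic to $\tau$. Lemma \ref{smoothing} concludes the proof. \qed

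\end{document}
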